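\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathcal N}\newcommand{\Z}{\mathcal Z}
\newcommand{\Y}{\mathcal Y}\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}\newcommand{\V}{\mathbb V}
\newcommand{\FF}{\mathbb F}\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}\newcommand{\wt}{\widetilde}
\newcommand{\LZ}{{}^{\mathbb L}\Z}\newcommand{\LP}{{}^{\mathbb L}\cP}
\newcommand{\red}{\mathrm{red}}\newcommand{\CH}{\mathrm{CH}}
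\newcommand{\Eu}{\mathrm{Eu}}\newcommand{\Den}{\mathrm{Den}}
\newcommand{\Pden}{\mathrm{Pden}}\newcommand{\ks}{\mathrm{ks}}
\newcommand{\cl}{\mathrm{cl}}\newcommand{\PR}{\mathrm{Pr}}

\title[A Kudla--Rapoport formula in every codimension]{A Kudla--Rapoport formula in every codimension for unitary Rapoport--Zink spaces with maximal parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We refine the Kudla--Rapoport formula at an unramified prime with maximal parahoric level from an equality of numbers to an equality of cycles. For any linearly independent collection of $\Z$- and $\Y$-divisors, we compute the vertical part of the derived intersection in the Chow group, by a closed formula in terms of Bruhat--Tits strata. For curves this proves the Tate-type conjecture of Cho, He and Zhang. For points, taking degrees recovers the Kudla--Rapoport formula and identifies its correction coefficients with the degrees of explicit zero-cycles.
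\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The Kudla--Rapoport conjecture \cite{KR11} expresses the intersection number of $n$ special divisors on an $n$-dimensional unitary Rapoport--Zink space as the derivative of a local density. Li and Zhang \cite{LZ} proved it at hyperspecial level. On the spaces $\N_n^{[h]}$ of maximal parahoric level there are two kinds of special divisors, and the derivative needs correction terms \cite{Cho22}.

Cho, He and Zhang \cite[Theorem 1.5]{CHZ} proved the corrected formula for $\Z$-divisors under a Tate-type hypothesis \cite[Conjecture 6.3]{CHZ}. It asks that the vertical part of an intersection of $n-1$ divisors meet special divisors as some combination of projective lines and Deligne--Lusztig curves does. They verified this for $h\in\{0,1,n-1,n\}$ and for $(n,h)=(4,2)$. Luo \cite{Luo} then proved the numerical formula in general, for both kinds of divisors, by a global argument that bypasses the hypothesis.

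These theorems give the degree of a zero-cycle. We compute the cycle class itself, in every codimension and for every $(n,h)$. The closest earlier results are the decompositions of special divisors on the Drinfeld half-plane \cite{KR00,San}, Terstiege's study of $\N_3^{[0]}$ \cite{Ter}, and \cite[Corollary 5.3.3]{LZ}, which treats curves on $\N_n^{[0]}$ numerically and leaves the multiplicities undetermined.

\subsection{The Kudla--Rapoport formula for cycles}\label{ss:results}
Let $p$ be odd, let $F_0$ be any finite extension of $\mathbb Q_p$, with uniformizer $\pi$ and residue field $\FF_q$, and let $F/F_0$ be unramified quadratic. Let $\N=\N_n^{[h]}$, and let $\V$ be its hermitian space of special homomorphisms. Put
\[
z=-q,\qquad (u)_r=\prod_{l=0}^{r-1}(1-uq^{2l}),\qquad \mu(H)=(-1)^cq^{c(c-1)}\quad(c=\dim_{\FF_{q^2}}H).
\]

A \emph{chain} of rank $m$ is a pair $\bL=(L,L')$ of rank $m$ lattices in $\V$, possibly degenerate, with $\pi L'\subset L\subset L'$. Choose a splitting $L'=A\oplus B$, $L=A\oplus\pi B$, and bases $x_1,\dots,x_a$ of $A$ and $y_1,\dots,y_b$ of $B$. Set $d=n-m$, $\Z(\bL)=\Z(L)\cap\Y(L')$, and
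\[
\LZ(\bL)=[\cO_{\Z(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\cO_{\Z(x_a)}\otimes^{\mathbb L}\cO_{\Y(y_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\cO_{\Y(y_b)}]\in\CH_d(\Z(\bL)).
\]
The Chow groups have rational coefficients and are defined in \S\ref{ss:chow}. The cycles of \cite[Theorem 1.5]{CHZ} are those with $L=L'$ and $m=n$. Let $\Z(\bL)_{\mathscr H}$ be the largest flat closed formal subscheme of $\Z(\bL)$. The \emph{vertical part} is $\LZ(\bL)_{\mathscr V}=\LZ(\bL)-[\Z(\bL)_{\mathscr H}]$.

A chain is \emph{integral} if $(L,L')\subset O_F$. In that case let $a_0$ be the rank of the form $(\,,)$ on $L/\pi L'$, and $b_0$ the rank of $\pi(\,,)$ on $L'/L$. Define the \emph{excesses}
\[
\epsilon=2a-a_0-(n-h),\qquad \epsilon'=2b-b_0-h.
\]

For a vertex lattice $\Lambda\subset\V$ of type $t=\dim\Lambda^\vee/\Lambda$, write $|t-h|=2e+1$. Its closed Bruhat--Tits stratum is $Y_\Lambda=\Z(\Lambda)$, of dimension $h+e$, if $t>h$. It is $Y_\Lambda=\Y(\Lambda^\vee)$, of dimension $n-h+e$, if $t<h$. Let $\xi$ and $\eta$ be the first Chern classes of the rank one parts $\cL,\cL'$ of the Lie algebras of the universal object and of its dual.

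\begin{definition}
Omitting terms with a negative power of $\xi$ or $\eta$, define $\fe_d(\Lambda)\in\CH_d(Y_\Lambda)$ by
\[
\fe_d(\Lambda)=
\begin{cases}
\displaystyle\frac1{(z^{h-t})_{e+1}}\sum_{\Lambda_1\supset\Lambda,\ t(\Lambda_1)>h}\mu(\Lambda_1/\Lambda)\,\xi^{\dim Y_{\Lambda_1}-d}\,[Y_{\Lambda_1}]&(t>h),\\[4mm]
\displaystyle\frac{z^{(n-d)(t-h)}}{(z^{t-h})_{e+1}}\sum_{\Lambda_1\subset\Lambda,\ t(\Lambda_1)<h}\mu(\Lambda/\Lambda_1)\,\eta^{\dim Y_{\Lambda_1}-d}\,[Y_{\Lambda_1}]&(t<h).
\end{cases}
\]
For a chain $\bM=(M,M')$ with $M\subset\Lambda$ and $M'\subset\Lambda^\vee$, put
\[
\chi^\circ_\Lambda(\bM)=z^{b(h-t)}\,(z^{h-t})_\kappa\,(z^{t-h})_{\kappa'}.
\]
Here $b=\dim M'/M$, and $\kappa,\kappa'$ are the dimensions of the kernels of $M/\pi M'\to\Lambda/\pi\Lambda^\vee$ and $M'/M\to\Lambda^\vee/\Lambda$. For all other chains put $\chi^\circ_\Lambda(\bM)=0$.
\end{definition}

\begin{theorem}\label{thm:main}
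For all $0\le h\le n$ and every chain $\bL$ of rank $n-d$, we have in $\CH_d(\Y(L)^\red)$
\[
\LZ(\bL)_{\mathscr V}=\sum_{t(\Lambda)>h}\Bigl(\sum_{\substack{\bM\supset\bL\\ \epsilon(\bM)>0}}\chi^\circ_\Lambda(\bM)\Bigr)\fe_d(\Lambda)
+\sum_{t(\Lambda)<h}\Bigl(\sum_{\substack{\bM\supset\bL\\ \epsilon(\bM)\le0<\epsilon'(\bM)}}\chi^\circ_\Lambda(\bM)\Bigr)\fe_d(\Lambda),
\]
where $\bM$ runs over integral chains of the same rank as $\bL$.
\end{theorem}

A second form of the result exhibits the derivative of a density. Define the \emph{primitive classes} $\LP(\bM)$ by $\LZ(\bL)=\sum_{\bM\supset\bL}\LP(\bM)$. Put $\mathrm m(c)=\prod_{l=1}^{c-1}(1-z^l)$ and
\[
\Eu(A)=\sum_{\Lambda\supset A,\ t>h}\frac{(z^{t-h}\eta)^{r}}{(q^2)_r}[Y_\Lambda],\qquad
\PR'(B)=\sum_{\pi B\subset B_1\subset B}\mu(B_1/\pi B)\,\LZ(B_1,B).
\]
In the first sum $r=\dim Y_\Lambda-(n-a)$, and terms with $r<0$ are omitted.

\begin{theorem}\label{thm:prim}
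Let $\bM$ be an integral chain with splitting $(A,B)$.
\begin{enumerate}
\item If $\epsilon,\epsilon'\le0$, then $\LP(\bM)$ is the class of a flat formal subscheme. The sum of these terms over $\bM\supset\bL$ is $[\Z(\bL)_{\mathscr H}]$.
\item If $\epsilon>0$, then $\LP(\bM)=\mathrm m(\epsilon)\,\Eu(A)\cdot\PR'(B)$ in $\CH_d(\Z(\bM)^\red)$.
\item If $\epsilon'>0$, then the formula obtained from \textup{(2)} by the duality $\N_n^{[h]}\cong\N_n^{[n-h]}$ holds.
\end{enumerate}
\end{theorem}

The primitive density polynomial of $A$ in a unimodular lattice of rank $n-h$ is $\prod_{l=h-n}^{\epsilon-1}(1-z^lX)$. It vanishes at $X=1$ exactly when $\epsilon>0$, and then $\mathrm m(\epsilon)$ is its normalized derivative, the Cho--Yamauchi constant \cite{CY,LZ}. So (2) equates a primitive special cycle with a derived density times an explicit cycle.

\begin{corollary}\label{cor:tate}
The class $\LZ(\bL)_{\mathscr V}$ is a locally finite rational combination of $d$-dimensional closed Bruhat--Tits strata of spaces $\N_{n_1}^{[h_1]}$ embedded in $\N$. In particular \cite[Conjecture 6.3]{CHZ} holds for all $(n,h)$, and it holds modulo rational equivalence.
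\end{corollary}

The case $d=0$ contains the Kudla--Rapoport formula. Put $c_t=z^{\binom t2-\binom h2}/(z^{h-t}-1)$. For $t<h$ these are the correction coefficients of \cite[Conjecture 8.8]{CHZ}.

\begin{theorem}\label{thm:deg}
We have $\deg\fe_0(\Lambda)=c_t$ for $t<h$ and $\deg\fe_0(\Lambda)=-c_t$ for $t>h$. For $\bL$ of rank $n$, the degree of the right side of Theorem \ref{thm:main} is the modified derived density $\partial\Den(\bL)$ of \eqref{eq:pden}. In particular $\mathrm{Int}_{n,h}(L)=\partial\Den_{n,h}(L)$ for all $n$, $h$ and $L$.
\end{theorem}

The numerical identity was first proved in \cite{Luo}. Our argument is local and uses no previously known case of it. We do not treat $p=2$, or the deeper parahoric levels considered in \cite{CHLZ}.

\begin{example}
On $\N_4^{[2]}$ all strata are projective planes. Let $L$ have rank $3$ and fundamental invariants $(0,1,2)$. Its primitive part in the sense of \cite{CHZ} is $\sum_{L\subset L'\subset\pi^{-1}L}\LP(L,L')$. Theorem \ref{thm:prim} evaluates this as $\ell_0+(1-q)(\ell_1+\dots+\ell_{q+1})$, where $\ell_0$ is a line in a plane of type $1$ and the other $\ell_i$ are lines in planes of type $3$. The class $\xi$ has degree $1$ on $\ell_0$ and $-q$ on the others. The total is $q^3-q+1$, the value of $\partial\Den^{4,2}_{L_{210}^\circ}$ found analytically in \cite[\S4]{CHZ}.
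\end{example}

\subsection{Strategy and novelty}
We embed $\N$ in a large Rapoport--Zink space in which our cycles are flat, an idea taken from Howard and Madapusi \cite{HM}. We then come back down one dimension at a time. A primitive cycle stays flat until an excess reaches $1$. At that moment the cycle attached to $A$ loses its generic fiber and becomes a sum of strata, each with multiplicity one (Proposition \ref{prop:crit}). This is the key step. All later restrictions take place on Deligne--Lusztig varieties and can be computed.

To control multiplicities we view the obstruction to lifting a special homomorphism as a point of a one-dimensional formal group, built on the model of Zink's functor $BT$ \cite{Zink}. Primitivity then becomes a Drinfeld level condition in the sense of \cite{KM}. Bad reduction is handled by decomposing along chains. The decomposition along lattices used in \cite{CHZ} does not separate horizontal from vertical parts, but this finer one does.

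\subsection{Notation and terminology}
\begin{itemize}
\item $\FF$ is the residue field of $O_{\breve F}$, and $\psi$ is an unramified additive character of $F_0$. We write $\psi(x,y)=\psi(\mathrm{tr}_{F/F_0}(x,y))$.
\item $W(\cdot)$ denotes Witt vectors relative to $O_{F_0}$, with Frobenius $\sigma$, Verschiebung $\mathsf V$ and Teichm\"uller map $[\,\cdot\,]$. For a lattice $\Gamma\subset\V$, $\Gamma_W$ is its span over the Witt ring in use.
\item $[N_1:N_2]$ denotes the length of $N_1/N_2$.
\item Dimensions, generic fibers and special fibers of formal subschemes are taken in the spectra of completed local rings at $\FF$-points.
\end{itemize}

\section{Rapoport--Zink spaces and special cycles}

\subsection{Basic properties}
Let $X$ be the universal object on $\N$, and $X'$ its dual with the conjugate $O_F$-action. We have $\lambda:X\to X'$ and $\lambda':X'\to X$ with $\lambda'\lambda=\pi$. The divisors $\Z(x)$ and $\Y(x)$ are the loci where $x:\overline{\mathcal E}\to X$ and $\lambda x:\overline{\mathcal E}\to X'$ are homomorphisms. We use the following known facts, for which see \cite{Cho18}, \cite[\S\S2, 5]{CHZ} and \cite[\S2]{Luo}.

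\smallskip\noindent(F1) $\N$ is regular of dimension $n$ and flat over $O_{\breve F}$. For $x\ne0$, $\Z(x)$ and $\Y(x)$ are Cartier divisors with normal bundles $\cL$ and $\cL'$, and $\Z(x)\subset\Y(x)\subset\Z(\pi x)$. The cycle $\Z(\bL)$ is empty unless $\bL$ is integral. If $\bL$ has rank $n$, it is a proper scheme supported on $\N^\red$.

\smallskip\noindent(F2) \emph{Duality.} Exchanging $X$ and $X'$ identifies $\N_n^{[h]}$ with $\N_n^{[n-h]}$ and multiplies the form by a uniformizer. It sends $(L,L')$ to $(L',\pi^{-1}L)$ and $\Lambda$ to $\Lambda^\vee$. It exchanges $(a,\epsilon,\kappa,\xi)$ with $(b,\epsilon',\kappa',\eta)$. Primed objects below are defined by this symmetry.

\smallskip\noindent(F3) \emph{Cancellation.} If $(x,x)=1$ then $\Z(x)\cong\N_{n-1}^{[h]}$, and if $(y,y)=\pi^{-1}$ then $\Y(y)\cong\N_{n-1}^{[h-1]}$. These are empty if $h=n$, respectively $h=0$. On them $X$ splits off a factor $\overline{\mathcal E}$, so special divisors restrict to special divisors.

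\smallskip\noindent(F4) \emph{Points.} A point over an algebraically closed field $K\supset\FF$ gives lattices $Q\subset P$ and $Q'\subset P'$ of colength one in $\V\otimes_{O_F}W(K)$. Here $P,P'$ are the degree zero parts of the Dieudonn\'e modules of $X,X'$, and $Q,Q'$ are the kernels of the maps to the Lie algebras. With the form extended $\sigma$-sesquilinearly,
\[
\pi Q'\subset Q\subset Q',\qquad [Q':Q]=h,\qquad P=Q'^\vee,\qquad P'=Q^\vee .
\]
The point lies on $\Z(x)$ if and only if $x\in Q$, and on $\Y(x)$ if and only if $x\in Q'$. Thus on $\Z(\Lambda)$ we have $t=h+1+2e$ with $e=[Q:\Lambda_W]$. By \cite[Theorem 1.1]{Cho18}, the $Y_\Lambda^\red$ are smooth, projective and irreducible of the dimensions stated in \S\ref{ss:results}, and they cover $\N^\red$.

\smallskip\noindent(F5) \emph{Generic fiber.} The period map is \'etale \cite[Proposition 5.17]{RZ} and sends $\Z(\bL)$ into a linear subspace of codimension $m$. So the generic fiber of $\Z(\bL)$ has codimension at least $m$. At a rigid point, $I=\mathrm{Hom}_{O_F}(T_p\overline{\mathcal E},T_pX)$ is a vertex lattice of type $h$. If the point lies on $\Z(\bL)$, then $L_F$ embeds isometrically in $I_F$. For $x\in L_F$, the point lies on $\Z(x)$, respectively $\Y(x)$, if and only if $x\in I$, respectively $x\in I^\vee$.

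\subsection{Cycle classes}\label{ss:chow}
Let $\Z\subset\N$ be a closed formal subscheme and $\mathcal U\subset\N$ a quasi-compact open. Filter the rational Grothendieck group of coherent sheaves on $\mathcal U$ supported on $\Z$ by the subgroups $F_d$ generated by sheaves of dimension at most $d$. Put $\CH_d(\Z)=\varprojlim_{\mathcal U}F_d/F_{d-1}$. For a scheme of finite type this is the usual rational Chow group, and derived restriction to a Cartier divisor induces the usual intersection product \cite{Ful}. On each $\mathcal U$ the lattice $Q$ stays between two fixed lattices, so all our sums of cycles are locally finite.

\section{Local equations and dimension estimates}

Fix $s\in\N(\FF)$ and let $(R,\fm)$ be the completed local ring at $s$.

\subsection{A formal group of obstructions}
Strict formal $O_{F_0}$-modules are equivalent to nilpotent displays, and they satisfy Grothendieck--Messing theory \cite{Zink,ACZ}. Let $Q_R\subset P_R$ be the degree zero part of the display of $X$ over $R$, whose operators we call $\mathsf F,\dot{\mathsf F}$. Put $\tau=\mathsf F\dot{\mathsf F}:Q_R\to P_R$. This map is $\sigma^2$-linear, and
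\begin{equation}\label{eq:tau}
\tau(\mathsf V(\omega)y)=\sigma(\omega)\mathsf F^2y\qquad(\omega\in W(R),\ y\in P_R).
\end{equation}
The display of $\overline{\mathcal E}$ has a basis $e_0,e_1$ with $\dot{\mathsf F}e_0=e_1$ and $\mathsf Fe_1=e_0$. So $O_F$-linear maps $\overline{\mathcal E}\to X$ over an Artinian local $R$-algebra $C$ correspond to the fixed points of $\tau$ in $Q_C$. Let $\Gamma_s\subset\V$ be the lattice of those over $\FF$.

Choose $v\in P_R$ and $v'\in P'_R$ lifting generators of $\cL$ and $\cL'$. Define $v_l\in P_R$ and $u_l\in R$ by
\[
v_0=\lambda'v',\qquad v_l\equiv[u_l]v \bmod Q_R,\qquad v_{l+1}=\tau(v_l-[u_l]v).
\]
Note that $u_0u_0'=\pi$.

\begin{proposition}\label{prop:G}
There are one-dimensional formal $O_F$-modules $G,G'$ over $R$, on which $\mu_{q^2-1}$ acts linearly, and $O_F$-linear maps $f:\Gamma_s\to G(R)=\fm$, $f':\Gamma'_s\to G'(R)$ and $\alpha:G'\to G$, with the following properties. The equations of $\Z(x)$ and $\Y(y)$ are $f(x)$ and $f'(y)$. We have $\alpha(f'(y))=f(\pi y)$, and
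\[
\alpha(T)=u_0T+_Gu_1T^{q^2}+_Gu_2T^{q^4}+_G\cdots.
\]
These data are compatible with the embeddings of \textup{(F3)}.
\end{proposition}

\begin{proof}
Let $C$ be an Artinian local $R$-algebra with residue field $\FF$. For an ideal $\fa$ put $P(\fa)=W(\fa)P_C$ and $Q(\fa)=P(\fa)\cap Q_C$. Define $G(C)=P(\fm_C)/(1-\tau)Q(\fm_C)$.

If $\fa\subset\fm_C$ and $\fa\fm_C=0$, then $\sigma$ kills $W(\fa)$, so $\tau$ kills $Q(\fa)$ by \eqref{eq:tau}. Induction on the length of $C$ shows that $1-\tau$ is injective on $Q(\fm_C)$ and that
\[
0\to\fa\otimes\cL\to G(C)\to G(C/\fa)\to0
\]
is exact. Since $[c+c_1]=[c]+[c_1]$ for $c\in\fm_C$ and $c_1\in\fa$, the same induction shows that $c\mapsto[c]v$ is a bijection $\fm_C\to G(C)$. This is our coordinate on $G$, and roots of unity act linearly in it.

For $x\in\Gamma_s$ choose a lift $\tilde x\in Q_C$, and let $f(x)$ be the class of $(\tau-1)\tilde x$. It does not depend on the lift, and it vanishes exactly when some lift is fixed by $\tau$. Let $\alpha$ be induced by $\lambda'$. In $G(C)$ we have $[c]v_l=[u_lc]v+[c^{q^2}]v_{l+1}$, which gives the series. Finally, a factor $\overline{\mathcal E}$ of $X$ has $P=Q$ and contributes nothing to $G$.
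\end{proof}

\subsection{The Kodaira--Spencer bound}
Let $S$ be a quotient of $R/\pi$, and let $S\to K$ be a map to an algebraically closed field. Write $Q,P,Q',P'$ for the specializations to $K$, identified rationally by $\lambda$. Suppose that $f(\Gamma)$ and $u_0,\dots,u_{\nu-1}$ vanish in $S$, where $\Gamma\subset\Gamma_s$ is a submodule and $0\le\nu\le\infty$. Put
\begin{equation}\label{eq:N}
N=\pi Q'+\Gamma_W+\sum_{l<\nu}W(K)v_l\subset Q,\qquad \rho=[N:\pi Q'].
\end{equation}
Given dual data $\Gamma',\nu'$, define $Q\subset N'\subset Q'$ and $\rho'=[N':Q]$ in the same way.

\begin{lemma}\label{lem:ks}
We have $\dim_K\Omega_{S/\FF}\otimes K\le n-\rho-\rho'$.
\end{lemma}

\begin{proof}
The de Rham module $P_S/\mathsf VW(S)P_S$ carries the Gauss--Manin connection, for which the image of $\mathsf F$ is horizontal. Differentiating the Hodge filtration and projecting to $\cL$ gives a linear map $\ks:Q\to\Omega_{S/\FF}\otimes K$. Similarly we get $\ks'$ on $Q'$. By duality, the degree zero Hodge filtrations of $X$ and $X'$ determine the whole Hodge filtration of $X$. So Grothendieck--Messing theory at $s$ and Nakayama's lemma show that $\ks\oplus\ks'$ is surjective.

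The elements of $\Gamma$, and the $v_l$ with $1\le l<\nu$, lie in $Q_S$ and in the image of $\mathsf F$. Hence $\ks$ kills them. If $\nu\ge1$ then $\lambda'$ maps the whole de Rham module into the filtration, so $\ks(v_0)=0$ too. By functoriality, $\ks(\pi y)=u_0\ks'(y)$ on $Q'$ and $\ks'(x)=u'_0\ks(x)$ on $Q$.

Since $u_0u_0'=0$, we may assume by symmetry that $u_0=0$ in $K$. Then $\ks$ factors through $Q/N$, and $\ks'$ modulo the image of $\ks$ factors through $Q'/N'$. These two spaces have total dimension $n-\rho-\rho'$.
\end{proof}

As a first consequence, $Y_\Lambda$ is reduced. Indeed, on $\Z(\Lambda)$ the map $\lambda'$ factors through $\Lambda\otimes\overline{\mathcal E}$, so $u_0=\pi=0$. The lemma with $\Gamma=\Lambda$ then bounds its tangent spaces by $h+e$.

\begin{lemma}\label{lem:moore}
Let $\nu<\infty$, and let $c$ be the $\FF_{q^2}$-dimension of the image of $\Gamma$ in $Q/\pi Q'$. Either $\rho=c+\nu$, or $N$ is $\tau$-stable and contains $\pi P'$.
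\end{lemma}

\begin{proof}
Let $N_l=\pi Q'+\Gamma_W+\sum_{i<l}W(K)v_i$, and let $x_1,\dots,x_c\in\Gamma$ give a basis of the image. Suppose the $x_i$ are dependent over $K$. Take a shortest relation $y=\sum[c_i]x_i\in\pi Q'$, with one coefficient equal to $1$. Then $\tau y-y$ lies in $N_0\cap\pi P'$. It is a shorter nontrivial combination, so it is not in $\pi Q'$. As $v_0$ generates $\pi P'/\pi Q'$, we get $v_0\in N_0$.

So if $\rho<c+\nu$, then $v_l\in N_l$ for $l=0$ or for some $l<\nu$. This $N_l$ contains $\pi P'\supset\tau(\pi Q')$ and $v_0,\dots,v_l$. Hence it is $\tau$-stable and equals $N$.
\end{proof}

\subsection{Heights of primes}
Let $\fp\ni\pi$ be a prime of $R$. Take $S=R/\fp$, let $K$ be an algebraic closure of its fraction field, and take $\Gamma,\nu,\Gamma',\nu'$ as large as possible. The rank of $\Omega_{S/\FF}$ is $\dim S$, so Lemma \ref{lem:ks} gives
\begin{equation}\label{eq:ht}
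\operatorname{ht}\fp\ge\rho+\rho'.
\end{equation}

\begin{proposition}\label{prop:ht}
Suppose $\fp$ lies on $\Z(\bL)$, where $\bL$ has splitting $(A,B)$. Let $\kappa_\fp$ be the dimension of $\{x\in A/\pi A:\fp\in\Y(\pi^{-1}x)\}$.
\begin{enumerate}
\item If $\nu<\infty$, then $\rho\ge a-\kappa_\fp+\nu$.
\item We have $\nu=\infty$ if and only if $\fp$ lies on some $Y_\Lambda$ with $t>h$. Then one can take $\Lambda\supset A$, and
\[
\rho\ge\operatorname{codim}Y_\Lambda=\tfrac12\bigl(n-h+1+(n-t)\bigr)\ge a+\tfrac12(1-\epsilon).
\]
\item If $\fp$ does not lie on $\N^\red$, then $\operatorname{ht}\fp\ge m+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose $x\in A$ equals $\pi y$ with $y\in Q'$. In characteristic $p$ we have $\pi=\mathsf V\sigma$, so $\sigma$ carries the coordinates of $y$ into $W(S)$. By \eqref{eq:tau}, $y=\tau y$ is then defined over $S$, which means $\fp\in\Y(\pi^{-1}x)$. Thus the image of $A$ in $Q/\pi Q'$ has dimension $a-\kappa_\fp$. The second alternative of Lemma \ref{lem:moore} would put every $\tau^lv_0$ in $Q$, forcing $\nu=\infty$. So the first alternative holds.

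(2) On $Y_\Lambda$ we have $\pi P'\subset\Lambda_W\subset Q$, so $\nu=\infty$. Conversely, let $\nu=\infty$. Then $\alpha=0$ over $S$, so $\fp$ lies on $\Z(\pi\Gamma_s')$, and hence on $\N^\red$ by (F1). The lattice $N$ is $\tau$-stable, so $N=\Gamma_{1,W}$ for a lattice $\Gamma_1\supset A$ in $\V$. Dualizing $\pi P'\subset N$ gives $\pi\Gamma_1^\vee\subset Q$. Hence $\Lambda=\Gamma_1+\pi\Gamma_1^\vee$ lies in $Q$. It is therefore integral, and it contains $\pi\Lambda^\vee$. So $\fp\in Y_\Lambda$ and $\rho\ge[\Lambda_W:\pi Q']=n-h-e$. Finally $n-t\ge a_0$, since $A$ maps isometrically to $\Lambda/\pi\Lambda^\vee$.

(3) Both $\nu$ and $\nu'$ are finite by (2), and $\nu+\nu'\ge1$ since $u_0u_0'\in\fp$. Replace $\bL$ by the largest chain in $L_F$ whose cycle contains $\fp$. Then $\kappa_\fp=\kappa'_\fp=0$, and we apply (1) and \eqref{eq:ht}.
\end{proof}

\section{Primitive cycles and horizontal parts}

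Fix $k\ge2n$ and embed $\N$ in $\wt\N=\N_{n+2k}^{[h+k]}$ by $2k$ applications of (F3). A tilde denotes the corresponding object on $\wt\N$. The reduced locus of $\wt\N$ has codimension greater than $n$. So by Proposition \ref{prop:ht}(3), for a chain $\bL$ of rank $m$ in $\V$, the special fiber of $\wt\Z(\bL)$ has codimension at least $m+1$. As $\wt\N$ is regular, we obtain:
\begin{equation}\label{eq:flat}
\text{\parbox{0.82\textwidth}{a closed subscheme of $\wt\Z(\bL)$ locally cut out in $\wt\N$ by $m$ equations is flat, and the equations form a regular sequence.}}
\end{equation}
In particular $\LZ(\bL)$ is the derived restriction of $\cO_{\wt\Z(\bL)}$ to $\N$, so it depends only on $\bL$.

\begin{lemma}\label{lem:res}
The derived restriction to $\N$ of a coherent sheaf supported on $\wt\Z(\bL)$ has class in $F_d$. If the sheaf is supported on the special fiber of $\wt\Z(\bL)$, the class lies in $F_{d-1}$. Moreover, $\CH_d(\Z(\bL)^\red)\to\CH_d(\Z(\bL))$ is injective.
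\end{lemma}

\begin{proof}
On each space between $\N$ and $\wt\N$, away from the reduced locus, $\Z(\bL)$ has codimension at least $m$ and its special fiber has codimension at least $m+1$. This follows from (F5) and Proposition \ref{prop:ht}(3).

We restrict one divisor at a time and check that codimension $\ge m$ is preserved, or $\ge m+1$ for sheaves on the special fiber. Let $\cF_0\subset\cF$ be the largest subsheaf supported on the reduced locus. For $\cF_0$ this is the usual property of Cartier divisors on schemes. A component of $\cF/\cF_0$ of the smallest allowed codimension is not contained in the reduced locus. By the bounds above it cannot lie in the divisor. So both Tor sheaves of $\cF/\cF_0$ have the required codimension.

On $\N$, the support of $\cF/\cF_0$ meets $\N^\red$ in dimension less than $d$. Hence $\cF\mapsto[\cF_0]$ is additive modulo $F_{d-1}$. It gives a left inverse to the last map.
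\end{proof}

Suppose $f(x)=0$ and $c=f'(\pi^{-1}x)$ is defined. Then $0=\alpha(c)=c\,(u_0+c(\cdots))$, and $u_0$ divides $\pi$. So $\Y(\pi^{-1}x)$ is open and closed in the generic fiber of $\Z(x)$. The dual statement also holds. It follows that the generic fiber of $\wt\Z(\bM)$ is open and closed in that of $\wt\Z(\bL)$ whenever $\bM\supset\bL$.

Let $\wt\cP(\bM)\subset\wt\Z(\bM)$ be defined by the ideal of sections supported on $\bigcup_{\bM_1\supsetneq\bM}\wt\Z(\bM_1)$. It is flat, and the generic fiber of $\wt\Z(\bL)$ is the disjoint union of those of the $\wt\cP(\bM)$ for $\bM\supset\bL$. Thus $\cO_{\wt\Z(\bL)}\to\bigoplus\cO_{\wt\cP(\bM)}$ is injective, with cokernel supported on the special fiber. By Lemma \ref{lem:res}, $\LP(\bM)$ is the derived restriction of $\cO_{\wt\cP(\bM)}$. Put $\cP(\bM)=\wt\cP(\bM)\cap\N$, and abbreviate $\cP(A,A)$ to $\cP(A)$ and $\cP(\pi B,B)$ to $\cP'(B)$.

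\begin{lemma}\label{lem:eq}
At a point $s$ of $\wt\Z(A)$, the subscheme $\wt\cP(A)$ is cut out by $a$ equations. Let $H$ be the kernel of $A/\pi A\to Q/\pi Q'$ at $s$. On $\wt\cP(A)$ the polynomial
\[
\Phi(T)=\prod_{x\in H}\bigl(T-f'(\pi^{-1}x)\bigr)
\]
divides $\alpha(T)$. If $\alpha$ vanishes at $s$, then $s\in\wt\cP(A)$.
\end{lemma}

\begin{proof}
Choose a basis of $A$ such that $x_1,\dots,x_\kappa$ give a basis of $H$. Put $A_i=\langle x_1,\dots,x_i\rangle$, and let $R_i$ be the quotient of $R$ defining $\wt\cP(A_i)$. We show that $R_{i+1}=R_i/(g_i)$ for some $g_i$. For $i\ge\kappa$ take $g_i=f(x_{i+1})$. This gives the right generic fiber, and the quotient is flat by \eqref{eq:flat}.

Let $i\le\kappa$. The elements $f'(\pi^{-1}x)\in R_i$ for $x\in A_i/\pi A_i$ are roots of $\alpha$, and their differences are units in $R_i[1/\pi]$. Let $\Phi_i$ be the monic polynomial with these roots. Since $R_i$ is flat, Weierstrass division gives $\alpha=\Phi_i\beta_i$.

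For $i<\kappa$ put $c=f'(\pi^{-1}x_{i+1})$ and $g_i=\beta_i(c)$, so that $f(x_{i+1})=\Phi_i(c)g_i$. The derivative of $\alpha$ is $u_0$ times a unit, so the two factors are comaximal in $R_i[1/\pi]$. The first factor defines the union of the $\Y(\pi^{-1}(x_{i+1}-x))$ for $x\in A_i$. Hence $R_i/(g_i)$ and $R_{i+1}$ have the same generic fiber. Both are flat, the former by \eqref{eq:flat}, so they are equal. If $\alpha$ vanishes at $s$, so does every $g_i$.
\end{proof}

By \eqref{eq:flat} and comparison of generic fibers, $\wt\cP(\bM)=\wt\cP(A)\cap\wt\cP'(B)$. So $\wt\cP(\bM)$ is locally cut out by $m$ equations.

Next, split the generic fiber of $\wt\cP(A)\cap\wt\Y(B)$ according to the lattice of those $y\in B$ for which the point lies on $\wt\Z(y)$. M\"obius inversion gives
\[
[\cO_{\wt\cP(\bM)}]=\sum_{\pi B\subset B_1\subset B}\mu(B_1/\pi B)\,[\cO_{\wt\cP(A)\cap\wt\Z(B_1,B)}]
\]
modulo sheaves on the special fiber of $\wt\Z(\bM)$. The intersections are Tor-independent by \eqref{eq:flat}. Lemma \ref{lem:res} now gives
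\begin{equation}\label{eq:factor}
\LP(\bM)=\LP(A)\cdot\PR'(B).
\end{equation}

\begin{proposition}\label{prop:hor}
If $\epsilon>0$ or $\epsilon'>0$, then $\cP(\bM)$ has empty generic fiber. Otherwise $\cP(\bM)$ is a flat local complete intersection of codimension $m$.
\end{proposition}

\begin{proof}
At a rigid point of $\cP(\bM)$, the space $A/\pi A$ embeds isometrically in $I/\pi I^\vee$ by (F5). Its radical has dimension $a-a_0$, so $2a-a_0\le n-h$. Thus $\epsilon\le0$, and dually $\epsilon'\le0$.

Now let $\fp\ni\pi$ lie on $\cP(A)$. Then $q^{2\kappa_\fp}$ roots of $\Phi$ vanish modulo $\fp$. Lemma \ref{lem:eq} gives $\nu\ge\kappa_\fp$, so by Proposition \ref{prop:ht}(1)
\begin{equation}\label{eq:rho}
\rho\ge a\quad\text{if }\nu<\infty.
\end{equation}
Assume $\epsilon,\epsilon'\le0$ and $\fp\in\cP(\bM)$. If $\nu=\infty$ then $\rho>a$ by Proposition \ref{prop:ht}(2). The same statements hold for $\rho'$. So \eqref{eq:ht} gives $\operatorname{ht}\fp\ge m+1$ for $\fp$ on $\N^\red$. For other $\fp$ this is Proposition \ref{prop:ht}(3). Hence the $m$ equations of $\cP(\bM)$, together with $\pi$, form a regular sequence.
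\end{proof}

This proves Theorem \ref{thm:prim}(1). Indeed, $\cO_{\Z(\bL)_{\mathscr H}}$ embeds in the direct sum of the structure sheaves of the flat $\cP(\bM)$, with cokernel of dimension less than $d$.

\section{Local modularity on Bruhat--Tits strata}

Fix $\Lambda$ of type $t=h+1+2e$, and put $V=\Lambda^\vee/\Lambda$. By (F1) and (F4),
\begin{equation}\label{eq:Zx}
\Z(x)\cdot[Y_\Lambda]=
\begin{cases}
\xi\,[Y_\Lambda]&\text{if }x\in\Lambda,\\
[Y_{\Lambda+O_Fx}]&\text{if $x\notin\Lambda$, $\Lambda+O_Fx$ is integral and $e\ge1$},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The divisor $\Y(y)$ misses $Y_\Lambda$ unless $y\in\Lambda^\vee$, and it restricts to $\eta$ if $y\in\Lambda$. We read $\Z(0)$ as $\xi$ and $\Y(0)$ as $\eta$. The next lemma is a Picard group version of the local modularity of \cite[\S6]{LZ} and \cite[Theorem 8.1]{Zha}.

\begin{lemma}\label{lem:mod}
For $y\in\Lambda^\vee$ we have $\sum_{x\in V}\psi(x,y)\Z(x)=z^{t-h}\Y(y)$ in $\operatorname{Pic}(Y_\Lambda)$.
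\end{lemma}

\begin{proof}
Map the degree zero de Rham modules of $X$ and $X'$ to $V\otimes\cO$ through $X\to X'\to\Lambda^\vee\otimes\overline{\mathcal E}$. The images of the filtrations and of the whole modules are subbundles $U\subset U_+$ and $U'\subset U'_+$. Their fibers are the quotients of $Q,P,Q',P'$ by $\Lambda_W$. So $U$ has rank $e$, $U_+/U=\cL$ and $U'_+/U'=\cL'$. By (F4), $U_+$ and $U'_+$ are the annihilators of the $q$-Frobenius pullbacks of $U'$ and $U$. Hence
\begin{equation}\label{eq:c1}
\xi=c_1(U_+)-c_1(U),\qquad -q\eta=c_1(U_+)-q^2c_1(U).
\end{equation}
If $e=0$ then $\xi=z\eta$ and $U'_+=V\otimes\cO$. The lemma follows in this case once we know that $\Y(y)$ is the zero scheme of $y$ as a section of $U'_+/U'$.

For every $e$, we claim that $\Z(x)\cap Y_\Lambda$ and $\Y(y)\cap Y_\Lambda$ are the schemes $\{x\in U\}$ and $\{y\in U'\}$. Each cycle is contained in the corresponding scheme and has the same points. Over a square-zero thickening, the crystalline lift of $x$ maps to the constant section $x$ of $V\otimes\cO$. The obstruction to deforming $x$ is its image in $U_+/U$, which vanishes if $x\in U$. The same argument applies to $y$, and this proves the claim.

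Let $e\ge1$, and let $\tau$ denote pullback by the $q^2$-Frobenius. Let $D$ be the variety of flags $U\subset U_+$ in $V$, of dimensions $e$ and $e+1$, with $\tau U\subset U_+$. It is smooth of dimension $t-1$, because Frobenius has zero differential. For a rational line $\ell$ and a rational hyperplane $H$, the loci $D_\ell=\{\ell\subset U\}$ and $D^H=\{U_+\subset H\}$ are varieties of the same kind for $V/\ell$ and $H$. So they are smooth divisors.

The spaces $U_j=U\cap\tau U\cap\dots\cap\tau^jU$ drop in dimension by one at each step until they reach the largest rational subspace of $U$. Off the $D_\ell$ we therefore have $U_{e-1}=\langle\tau^{e-1}u\rangle$, $U=\langle u,\dots,\tau^{e-1}u\rangle$ and $U_+=U+\tau U$ for some vector $u$. In particular $D$ is irreducible, and so are $D_\ell$ and $D^H$.

The space $U_j$ is the kernel of
\[
\delta_j:\bigoplus_{l=0}^j\tau^lU\to\bigoplus_{l=0}^{j-1}\tau^lU_+,\qquad (s_l)\mapsto(s_l-s_{l+1}).
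\]
Let $\Delta$ be the divisor of $\det\delta_e$. Let $\Delta_H$ be the divisor of the determinant of $(\delta_{e-1},\,s_0\bmod H)$. Writing $\{j\}=(q^{2j}-1)/(q^2-1)$, their classes are
\[
\Delta=\{e\}c_1(U_+)-\{e+1\}c_1(U),\qquad\Delta_H=\{e-1\}c_1(U_+)-\{e\}c_1(U).
\]
The description of the $U_j$ and the symmetry under $\mathrm{GL}(V)$ give $\Delta=m_1\sum_\ell D_\ell$ and $\Delta_H=m_2\sum_{\ell\subset H}D_\ell+m_3D^H$.

Fix a rational $U_+\not\subset H$ and move $U$ in a general pencil. This line meets $D_\ell$ transversally once for each $\ell\subset U_+$, and it misses $D^H$. Comparing degrees gives $m_1=m_2=1$. Next fix a rational $U\subset H$ and move $U_+$ in a general pencil. This line meets $D^H$ once and misses $D_\ell$ for $\ell\not\subset H$. So $m_3$ is its degree against $\Delta_H-\Delta$, namely $q^{2e-2}$.

Now pull back to $Y_\Lambda$. The divisor $D_\ell$ becomes $\Z(x)$ for a generator $x$ of $\ell$. The divisor $D^{y^\perp}$ becomes the Frobenius pullback of $\{y\in U'\}$, which is $q\Y(y)$. For $y\in\Lambda$ the sum in the lemma is
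\[
\xi+(q^2-1)\Delta=q^{2e}\bigl(c_1(U_+)-q^2c_1(U)\bigr)=z^{2e+1}\eta
\]
by \eqref{eq:c1}. For $y\notin\Lambda$, put $H=y^\perp$. Since $\Delta-\xi=q^2\Delta_H$, the sum is
\[
\xi-\Delta+q^2\sum_{\ell\subset H}D_\ell=-q^{2e}D^H=z^{2e+1}\Y(y).\qedhere
\]
\end{proof}

\section{Vertical parts and the proof of the main theorem}

\subsection{The case of excess one}
\begin{proposition}\label{prop:crit}
Let $A$ be integral with $\epsilon=1$. Then $\LP(A)=\sum[Y_\Lambda]$, summed over the vertex lattices $\Lambda\supset A$ of type $n-a_0>h$.
\end{proposition}

\begin{proof}
The generic fiber of $\cP(A)$ is empty. Let $\fp$ be a minimal prime of its ideal $J\subset R$. Then $\operatorname{ht}\fp\le a$ by Lemma \ref{lem:eq}, so $\fp$ lies on $\N^\red$ by Proposition \ref{prop:ht}(3). If $\nu$ were finite, then $\nu'=\infty$, so $\rho'\ge1$, and $\rho\ge a$ by \eqref{eq:rho}. This contradicts \eqref{eq:ht}. So $\nu=\infty$. By Proposition \ref{prop:ht}(2), $\fp$ has height $a$ and is the ideal of one of the stated $Y_\Lambda$.

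It follows that the $a$ equations form a regular sequence, and $\LP(A)$ is the fundamental cycle of $\cP(A)$. Every stated $Y_\Lambda$ occurs, because $\alpha$ vanishes on it.

To find its multiplicity, take $s\in Y_\Lambda$ with $\Gamma_s=\Lambda$; this excludes only the smaller strata. Put $S=R/(J+\fm^2)$. The $q^{2\kappa}$ roots of $\Phi$ are permuted by $\mu_{q^2-1}$, so their sum is zero and $\Phi=T^{q^{2\kappa}}$ over $S$. Hence $u_0,\dots,u_{\kappa-1}$ vanish in $S$.

Form $N\subset\Lambda_W$ as in \eqref{eq:N}, with $K=\FF$, $\Gamma=A$ and $\nu=\kappa$. We claim that $N=\Lambda_W$. As $[\Lambda_W:\pi Q']=a$, this holds in the first case of Lemma \ref{lem:moore}. In the second case $N=\Gamma_{1,W}$ with $\pi\Gamma_1^\vee\subset\Gamma_s=\Lambda$. Then $\Gamma_1\supset A+\pi\Lambda^\vee$, which is $\Lambda$ because $n-t=a_0$.

Next we show that $u_0=0$ in $S$ also when $\kappa=0$. In this case $\pi P'\subset N=\pi Q'+A_W$, so there is $y\in P'\setminus Q'$ with $\lambda'y\in A_W$. Since $\fm^2S=0$ and $p$ is odd, the degree zero de Rham modules over $S$ are $P\otimes S$ and $P'\otimes S$, functorially in homomorphisms. The element $y\otimes1$ generates $\cL'$. Its image under $\lambda'$ lies in the span of $A$, hence in the Hodge filtration. So $u_0=0$.

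Thus $\pi=0$ in $S$. By Lemma \ref{lem:ks}, $R/J$ has embedding dimension at most $n-a$. It is therefore regular, and the multiplicity is one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prim}}
By \eqref{eq:factor} and duality, it remains to prove $\LP(A)=\mathrm m(\epsilon)\Eu(A)$ for $\epsilon\ge1$, as classes supported on $\Z(A)^\red$. The case $\epsilon=1$ is Proposition \ref{prop:crit}.

For $\epsilon>1$ write $\N=\Z(x_0)\subset\N_{n+1}^{[h]}\subset\wt\N$ with $(x_0,x_0)=1$. On $\N_{n+1}^{[h]}$ the excess of $A$ is $\epsilon-1$. Put $\Theta_e=\sum[Y_\Lambda]$, summed over $\Lambda\supset A$ of type $h+1+2e$, and $\Theta_{-1}=0$. Let $\Theta^+_e$ and $\Eu^+(A)$ be the analogous classes on $\N_{n+1}^{[h]}$. We claim that
\begin{equation}\label{eq:rec}
\Z(x_0)\cdot\Theta_e^+=z^{2e+1}\eta\,\Theta_e+\bigl(1-z^{n-h-a_0+1-2e}\bigr)\Theta_{e-1}.
\end{equation}

Apply \eqref{eq:Zx}. The lattices containing $x_0$ contribute $\xi\Theta_e$. The others contribute terms $[Y_\Lambda]$ with $\Lambda\supset A$ of type $h-1+2e$. Fix such a $\Lambda$, and let $\bar A$ be the image of $A$ in $\Lambda/\pi\Lambda^\vee$. The lattices contributing $[Y_\Lambda]$ correspond to the isotropic lines of $\Lambda/\pi\Lambda^\vee\oplus\FF_{q^2}x_0$ orthogonal to $\bar A$ but not to $x_0$. Their number is $n_{-1}$, where $n_c$ is the number of vectors of norm $c$ in $\bar A^\perp$.

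The number $n_c$ is the same for all $c\ne0$. So $n_0-n_{-1}$ is the Gauss sum of $\bar A^\perp$. Each dimension of the radical contributes a factor $z^2$ and each nondegenerate dimension a factor $z$, so the sum is $z^{n-t(\Lambda)-a_0}$. Also $(n_0-1)/(q^2-1)$ counts the lattices of type $h+1+2e$ between $A$ and $\Lambda$. Collecting terms,
\[
\Z(x_0)\cdot\Theta^+_e=\sum_{\Lambda_1}\sum_{x\in\Lambda_1^\vee/\Lambda_1}\Z(x)\cdot[Y_{\Lambda_1}]+\bigl(1-z^{n-h-a_0+1-2e}\bigr)\Theta_{e-1},
\]
where $\Lambda_1$ runs over the lattices in $\Theta_e$. Lemma \ref{lem:mod} with $y=0$ gives \eqref{eq:rec}.

Put $r=a-(n-h)+e$. By \eqref{eq:rec}, the coefficient of $\eta^r\Theta_e$ in $\Z(x_0)\cdot\Eu^+(A)$ is
\[
\frac{z^{(2e+1)r}}{(q^2)_r}\Bigl((1-z^{2r})+z^{2r}\bigl(1-z^{n-h-a_0-1-2e}\bigr)\Bigr)=\frac{z^{(2e+1)r}}{(q^2)_r}\,(1-z^{\epsilon-1}).
\]
So $\Z(x_0)\cdot\Eu^+(A)=(1-z^{\epsilon-1})\Eu(A)$, and induction on $\epsilon$ finishes the proof.\qed

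\subsection{Proof of Theorem \ref{thm:main}}
Consider rational valued functions on the set of vertex lattices of type greater than $h$. Let $\mathbf 1_\Lambda$ be the indicator function of the lattices containing $\Lambda$. Every function is uniquely $\varphi=\sum\gamma_\Lambda\mathbf 1_\Lambda$. Say that $\varphi$ has \emph{level $d$} if $\gamma_\Lambda=0$ whenever $\dim Y_\Lambda<d$. In that case put
\[
\cl_d(\varphi)=\sum_\Lambda\gamma_\Lambda\,\xi^{\dim Y_\Lambda-d}[Y_\Lambda]=\sum_\Lambda\varphi(\Lambda)\,(z^{h-t})_{e+1}\,\fe_d(\Lambda).
\]
The second equality is M\"obius inversion.

\begin{lemma}\label{lem:diag}
For $\varphi$ of level $d\ge1$ we have $\Z(x)\cdot\cl_d(\varphi)=\cl_{d-1}(\varphi_1)$ and $\Y(y)\cdot\cl_d(\varphi)=\cl_{d-1}(\varphi_2)$, where
\[
\varphi_1(\Lambda)=1_{x\in\Lambda}\,\varphi(\Lambda),\qquad\varphi_2(\Lambda)=z^{h-t(\Lambda)}1_{y\in\Lambda^\vee}\,\varphi(\Lambda)
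\]
have level $d-1$. For $\varphi=\mathbf 1_{\Lambda_0}$ the identities hold in $\CH_{d-1}(Y_{\Lambda_0})$.
\end{lemma}

\begin{proof}
We may take $\varphi=\mathbf 1_{\Lambda_0}$. The first identity is \eqref{eq:Zx}. In the second, both sides vanish unless $y\in\Lambda_0^\vee$. In that case Lemma \ref{lem:mod} and the first identity give the function whose value at $\Lambda\supset\Lambda_0$ is $z^{h-t(\Lambda_0)}\sum_{x\in\Lambda/\Lambda_0}\psi(x,y)$. This equals $\varphi_2(\Lambda)$, since $|\Lambda/\Lambda_0|=z^{t(\Lambda_0)-t(\Lambda)}$.
\end{proof}

Let $\bM$ be integral with $\epsilon>0$. Add to $\V$ a unimodular lattice $E$ of rank $\epsilon-1$, so that the excess of $A$ becomes $1$. By Proposition \ref{prop:crit}, on this larger space $\LP(A)=\cl(\varphi)$, where $\varphi(\Lambda_1)$ counts the vertex lattices of type $n+\epsilon-1-a_0$ between $A$ and $\Lambda_1$. By Lemma \ref{lem:diag}, its restriction to $\N$ is the class of the function $\Lambda\mapsto\varphi(\Lambda\oplus E)$.

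Let $\Lambda\supset A$ and $\Lambda_1=\Lambda\oplus E$. The space $\Lambda_1/\pi\Lambda_1^\vee$ has dimension $2a-a_0-2-2e$. The image $\bar A$ has dimension $a-\kappa$, and its form has rank $a_0$. So $\bar A^\perp$ modulo its radical has dimension $2(\kappa-e-1)$. The lattices counted by $\varphi$ correspond to the Lagrangian subspaces of this quotient. Their number is
\[
\prod_{l=1}^{\kappa-e-1}(1+q^{2l-1})=\frac{(z^{h-t})_\kappa}{(z^{h-t})_{e+1}}.
\]

By Lemma \ref{lem:diag}, multiplication by $\PR'(B)$ kills the value at $\Lambda$ unless $B\subset\Lambda^\vee$. In that case it multiplies the value by
\[
\sum_{H\subset(B\cap\Lambda)/\pi B}\mu(H)z^{(b-\dim H)(h-t)}=z^{b(h-t)}(z^{t-h})_{\kappa'},
\]
by the $q$-binomial theorem. So \eqref{eq:factor} gives
\begin{equation}\label{eq:closed}
\LP(\bM)=\sum_{t(\Lambda)>h}\chi_\Lambda^\circ(\bM)\,\fe_d(\Lambda)\qquad\text{if }\epsilon>0.
\end{equation}
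The last multiplication involves only strata with $A\subset\Lambda$ and $B\subset\Lambda^\vee$. These lie in $\Z(M)$, so \eqref{eq:closed} holds in $\CH_d(\Z(M)^\red)$.

Duality multiplies $\chi^\circ_\Lambda(\bM)$ by $z^{m(t-h)}$. Hence in $\CH_d(\Y(M')^\red)$ we have
\begin{equation}\label{eq:closed2}
\LP(\bM)=\sum_{t(\Lambda)<h}\chi_\Lambda^\circ(\bM)\,\fe_d(\Lambda)\qquad\text{if }\epsilon'>0.
\end{equation}
Both supports lie in $\Y(L)$ when $\bM\supset\bL$. Summing over $\bM$ and using Theorem \ref{thm:prim}(1) proves the theorem.\qed

\begin{proof}[Proof of Corollary \ref{cor:tate}]
By duality it suffices to treat $\xi^r[Y_\Lambda]$ with $t>h$. Choose $y\in\Lambda^\vee$ with $(y,y)=\pi^{-1}$. Lemma \ref{lem:mod} writes $\xi[Y_\Lambda]$ as a combination of smaller strata and of $\Y(y)\cap Y_\Lambda$. The latter is a stratum of $\N_{n-1}^{[h-1]}$, or is empty. Now induct on $r$.

By (F3), a one-dimensional stratum is a projective line in $\N_2^{[1]}$, or a Deligne--Lusztig curve in $\N_3^{[0]}$ or $\N_3^{[3]}\cong\N_3^{[0]}$. A nondegenerate lattice of rank $n-1$ lies in only finitely many vertex lattices, so in the setting of \cite[Conjecture 6.3]{CHZ} the sum is finite.
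\end{proof}

\section{Weighted representation densities and degrees}

In this section all chains are integral of rank $n$. Let $I=\langle1\rangle^w\oplus\langle\pi\rangle^{w'}$. Take the Haar probability measure on the linear maps $\V\to I_F$ sending $L$ into $I$ and $L'$ into $I^\vee$. Pulling back the form of $I$ gives a measure on the compact group of hermitian forms on $\V$ for which $\bL$ is integral. Let $\delta(\bL;w,w')$ be its density at the given form of $\V$, relative to Haar probability measure. For $L=L'$ this is the classical density $\Den(I,L)$. Put
\[
\Den(\bL;w,w')=z^{(w+w'-n)\operatorname{val}L'}\,q^{2bw'-b^2}\,\delta(\bL;w,w').
\]

Up to a constant independent of $\bL$, the prefactor is the ratio of the volumes of the two compact groups. Sorting maps by the preimage $\bM$ of $(I,I^\vee)$, as in \cite{CY}, therefore gives $\Den(\bL)=\sum_{\bM\supset\bL}\Pden(\bM)$, where
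\begin{equation}\label{eq:Pden}
\Pden(\bM;w,w')=z^{(w+w'-n)\operatorname{val}M'}q^{2bw'-b^2}\prod_{l=0}^{2a-a_0-1}(1-z^{l-w})\prod_{l=0}^{2b-b_0-1}(1-z^{l-w'}).
\end{equation}
Indeed, the maps with preimage $\bM$ are those injective on both graded pieces. On this locus the Gram map is smooth, and its off-diagonal block is equidistributed. The two products are the normalized numbers of isometric embeddings of the graded pieces; see \cite[\S3]{LZ}.

So $\Den(\bL)$ is a Laurent polynomial in $X_1=z^{n-h-w}$ and $X_2=z^{h-w'}$. At $(w,w')=(n-t,t)$, the expression \eqref{eq:Pden} vanishes unless $\bM=(\Lambda,\Lambda^\vee)$ with $\Lambda$ of type $t$. In that case it equals
\[
g_t=q^{t^2}\prod_{l=1}^{n-t}(1-z^{-l})\prod_{l=1}^t(1-z^{-l}).
\]
In particular $\Den(\bL)$ vanishes at $X_1=X_2=1$, since $\V$ has no vertex lattice of type $h$. Let $\partial_i$ denote $-g_h^{-1}\partial/\partial X_i$ at that point. Put $\chi_\Lambda(\bL)=z^{b(h-t)}$ if $\bL\subset(\Lambda,\Lambda^\vee)$, and $\chi_\Lambda(\bL)=0$ otherwise. Define
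\begin{equation}\label{eq:pden}
\partial\Den(\bL)=\partial_1\Den(\bL)+\sum_{t(\Lambda)<h}c_t\,\chi_\Lambda(\bL).
\end{equation}
For $L=L'$ this is $\partial\Den_{n,h}(L)$, by \cite[Conjecture 8.8 and Proposition 8.9]{CHZ}. The next identity is a form of the duality by which Cho found the correction terms \cite{Cho22}.

\begin{lemma}\label{lem:interp}
We have $(\partial_2-\partial_1)\Den(\bL)=\sum_\Lambda c_t\,\chi_\Lambda(\bL)$, summed over all vertex lattices.
\end{lemma}

\begin{proof}
Put $N_0=\mathrm{Hom}(L',O_F)$ and $N_1=\mathrm{Hom}(L,O_F)$. For a hermitian form $\beta$ on the dual of $\V$, let $\ell(\cdot,\cdot)$ be the length of the nondegenerate quotient of the $F/O_F$-valued pairing that $\beta$ induces between two lattices. Put $\ell_0=\ell(N_0,N_0)$ and $\ell_1=\ell(N_1,\pi N_1)$.

We have $\int_{O_F}\psi(\pi^{-j}x\bar x)\,dx=z^{-j}$ for $j\ge0$. So the Fourier transform of our measure at $\beta$ is $z^{-w\ell_0-w'\ell_1}$. The density is constant on the open orbit of the given form under $\mathrm{Aut}(\bL)$. Hence $\delta(\bL;w,w')$ is a finite combination of these monomials, with coefficients independent of $w$ and $w'$.

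The inequalities $\ell_0\le\ell(N_1,N_0)\le\ell_0+b$ and $\ell_1\le\ell(N_1,N_0)\le\ell_1+a$ give $-b\le\ell_0-\ell_1\le a$. So the restriction of $z^{b(h-w')}\Den(\bL)$ to $w+w'=n$ is a polynomial $\mathsf p(u)$ of degree at most $n$ in $u=z^{w'}$. It satisfies $\mathsf p(z^t)=g_t\sum_{t(\Lambda)=t}\chi_\Lambda(\bL)$ and $\mathsf p(z^h)=0$.

Let $\Pi(u)=\prod_{t=0}^n(u-z^t)$, so that $\Pi'(z^t)=(-1)^nz^{\binom{n+1}2-\binom{t+1}2}g_t$. The residues of $\mathsf p(u)/((u-z^h)\Pi(u))$ sum to zero. This gives
\[
\frac{z^h\mathsf p'(z^h)}{g_h}=\sum_{t\ne h}c_t\,\frac{\mathsf p(z^t)}{g_t}.
\]
On this line $X_1=u/z^h=X_2^{-1}$, so the left side is $(\partial_2-\partial_1)\Den(\bL)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
The joins of minimal chains above $\bL$ are the chains $(L+H',L'+\pi^{-1}H)$, with $H\subset L/\pi L'$ and $H'\subset L'/L$. The M\"obius function equals $\mu(H)\mu(H')$ on these and vanishes elsewhere. Passing to such a chain changes $b$ by $\dim H-\dim H'$. So the $q$-binomial theorem shows that $\chi_\Lambda^\circ$ is the M\"obius transform of $\chi_\Lambda$.

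By Lemma \ref{lem:interp}, the M\"obius transform of $\partial\Den$ at $\bM$ is therefore
\begin{equation}\label{eq:two}
\partial_1\Pden(\bM)+\sum_{t<h}c_t\chi^\circ_\Lambda(\bM)=\partial_2\Pden(\bM)-\sum_{t>h}c_t\chi^\circ_\Lambda(\bM).
\end{equation}
By \eqref{eq:Pden}, $\partial_2\Pden(\bM)=0$ if $\epsilon>0$, and $\partial_1\Pden(\bM)=0$ if $\epsilon'>0$. One of the two cases occurs, since otherwise $M$ would be a vertex lattice of type $h$. Comparing with \eqref{eq:closed} and \eqref{eq:closed2}, we see that it only remains to compute $\deg\fe_0(\Lambda)$.

Let $t=h+1+2e$. If $e=0$, then $\xi=z\eta$ on $Y_\Lambda$, and $\eta=\Y(y)$ for every $y\in\Lambda^\vee$. Intersecting $h$ such divisors, for orthogonal $y$ of norm $\pi^{-1}$, gives a zero-dimensional stratum of $\N_{n-h}^{[0]}$, which is a reduced point. Thus $\deg\fe_0(\Lambda)=z^h/(1-z^{-1})=-c_{h+1}$.

For $e\ge1$, write $\Lambda=A\oplus\pi B$ orthogonally with $B\cong\langle\pi^{-1}\rangle^{h+1}$, and let $\bM=(\Lambda,A\oplus B)$. Then $\epsilon=2e-1$ and $\epsilon'=1$, and $\Z(\bM)$ is empty by (F3). If $\chi^\circ_{\Lambda_1}(\bM)\neq0$, then $\Lambda_1\supset\Lambda$ and $t(\Lambda_1)>h$. So \eqref{eq:closed} and \eqref{eq:two} give
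\[
\sum_{\Lambda_1\supset\Lambda}\chi^\circ_{\Lambda_1}(\bM)\deg\fe_0(\Lambda_1)=0=\sum_{\Lambda_1\supset\Lambda}\chi^\circ_{\Lambda_1}(\bM)\,c_{t(\Lambda_1)}.
\]
As $h-t$ is odd, $\chi^\circ_\Lambda(\bM)\ne0$. Induction on $e$ gives $\deg\fe_0(\Lambda)=-c_t$. For $t<h$, duality gives
\[
\deg\fe_0(\Lambda)=z^{n(t-h)}\,\frac{z^{\binom{n-t}2-\binom{n-h}2}}{1-z^{t-h}}=c_t.\qedhere
\]
\end{proof}

\begin{thebibliography}{CHLZ}
\bibitem[ACZ]{ACZ} T. Ahsendorf, C. Cheng, T. Zink, \emph{$\mathcal O$-displays and $\pi$-divisible formal $\mathcal O$-modules}, J. Algebra 457 (2016).
\bibitem[Cho18]{Cho18} Sungyoon Cho, \emph{The basic locus of the unitary Shimura variety with parahoric level structure, and special cycles}, arXiv:1807.09997.
\bibitem[Cho22]{Cho22} Sungyoon Cho, \emph{Special cycles on unitary Shimura varieties with minuscule parahoric level structure}, Math. Ann. 384 (2022).
\bibitem[CHLZ]{CHLZ} Sungyoon Cho, Q. He, C.-h. Lee, Z. Zhang, \emph{Arithmetic Siegel--Weil formulas for unitary Shimura varieties with Iwahori levels}, arXiv:2611.32570.
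\bibitem[CHZ]{CHZ} Sungyoon Cho, Q. He, Z. Zhang, \emph{On the Kudla--Rapoport conjecture for unitary Shimura varieties with maximal parahoric level structure at unramified primes}, arXiv:2312.16906.
\bibitem[CY]{CY} Sungmun Cho, T. Yamauchi, \emph{A reformulation of the Siegel series and intersection numbers}, Math. Ann. 377 (2020).
\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[HM]{HM} B. Howard, K. Madapusi, \emph{Kudla's modularity conjecture on integral models of orthogonal Shimura varieties}, arXiv:2211.05108.
\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108, 1985.
\bibitem[KR00]{KR00} S. Kudla, M. Rapoport, \emph{Height pairings on Shimura curves and $p$-adic uniformization}, Invent. Math. 142 (2000).
\bibitem[KR11]{KR11} S. Kudla, M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. 184 (2011).
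\bibitem[LZ]{LZ} C. Li, W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Luo]{Luo} Y. Luo, \emph{Kudla--Rapoport conjecture for unramified maximal parahoric level}, arXiv:2504.18528.
\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.
\bibitem[San]{San} S. Sankaran, \emph{Unitary cycles on Shimura curves and the Shimura lift I}, Doc. Math. 18 (2013).
\bibitem[Ter]{Ter} U. Terstiege, \emph{Intersections of special cycles on the Shimura variety for $\mathrm{GU}(1,2)$}, J. reine angew. Math. 684 (2013).
\bibitem[Zha]{Zha} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, arXiv:2112.11994.
\bibitem[Zink]{Zink} T. Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).
\end{thebibliography}
\end{document}
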